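\documentclass{article}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\O}{\mathcal{O}}

\title{Non-rational deformations of rational singularities in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using two subtori which are tangent in characteristic $p$, we show that Elkik's theorem fails in every positive characteristic: a rational singularity can have a deformation whose total space and general fiber are not even pseudo-rational.
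\end{abstract}

\section{Introduction}

Fix a prime $p$ and an algebraically closed field $k$ of that characteristic.
A normal Cohen-Macaulay variety $V$ over $k$ has \textit{rational singularities} if it has a resolution $\pi \colon \tilde{V} \to V$ with $R\pi_{\ast}\O_{\tilde{V}} = \O_V$ and $R\pi_{\ast}\omega_{\tilde{V}} = \omega_V$.
The choice of the resolution does not matter (\cite{CR}).
Lipman and Teissier \cite{LT} found a weaker condition which needs no resolution.
A normal Cohen-Macaulay excellent local ring $R$ with a dualizing complex is \textit{pseudo-rational} if $\pi_{\ast}\omega_Y = \omega_R$ for every proper birational morphism $\pi \colon Y \to \Spec R$ with $Y$ normal.

In characteristic zero the two notions agree, and a theorem of Elkik \cite{El} says that they are stable under deformation.
Murayama \cite{Mu2} extends this to quasi-excellent $\Q$-algebras, and Kov\'acs and Schwede \cite{KS} prove the analogue for Du Bois singularities.
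Elkik's proof rests on Grauert-Riemenschneider vanishing, which is false in characteristic $p$.

The substitutes available in positive and mixed characteristic put a condition on Frobenius.
$F$-rationality deforms (\cite{FW}, \cite{HH}) and implies pseudo-rationality (\cite{Sm}).
Ma and Schwede \cite{MS} show that a mixed characteristic deformation of an $F$-rational singularity is pseudo-rational.
Kawakami, Takagi and Yoshikawa \cite[Theorem B]{KTY} show that the Witt vector variant, quasi-$F$-rationality, deforms if the total space is assumed to be quasi-$F$-injective.
None of these results covers all rational singularities, and to our knowledge the following has remained open.

\begin{Ques}\label{question}
Let $R$ be an excellent local ring with a dualizing complex and $s \in R$ a non-zero-divisor.
If $R/sR$ is pseudo-rational, is $R$ pseudo-rational?
\end{Ques}

We answer it in the negative, for every $p$.
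Put $d = 3$ if $p \leq 3$ and $d = 5 + \lceil \log_2 \log_2 p \rceil$ otherwise.

\begin{Thm}\label{main}
There exist a normal Cohen-Macaulay affine variety $X$ over $k$, a flat morphism $X \to \A^1$ of relative dimension $d$ and a closed point $o \in X_0$ with the following properties.
\begin{description}
\item{(i)} The fiber $X_0$ has rational singularities.
\item{(ii)} For every $c \in k^{\times}$, the fiber $X_c$ is a normal variety which is not pseudo-rational.
\item{(iii)} The local ring $\O_{X,o}$ is not pseudo-rational.
\end{description}
\end{Thm}

Grothendieck's localization problem asks whether a property of the closed fiber of a flat local homomorphism of excellent rings passes to the other fibers (see \cite{Mu1}).
For pseudo-rationality it does not:

\begin{Cor}\label{localization}
The flat local homomorphism $\O_{\A^1, 0} \to \O_{X, o}$ has a pseudo-rational closed fiber, and its generic fiber is not pseudo-rational.
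\end{Cor}

The same equations give a negative answer to Question \ref{question} in mixed characteristic.

\begin{Thm}\label{mixed}
Let $\Lambda$ be a complete discrete valuation ring of characteristic zero with residue field $k$.
If the ramification index of $\Lambda$ is large enough in terms of $p$, then $X_0$ has a flat lifting to $\Lambda$ which is not pseudo-rational at $o$.
\end{Thm}

\begin{Rem}
For $p = 2$ and $p = 3$, the threefold $X_c$ has a hypersurface singularity
\[
w_1^3 + w_2^5 = (\text{unit}) \cdot v^2(v-u^2)^2 \quad \text{and} \quad w_1^2 + w_2^5 = (\text{unit}) \cdot v^3(v-u^3)^2
\]
respectively.
Products with affine spaces give examples of every relative dimension larger than $d$.
\end{Rem}

The construction depends on one feature of characteristic $p$: the subtori $y = 1$ and $y = x^p$ of $\G_m^2$ meet in a single point with multiplicity $p$, instead of crossing at $p$ points.
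We place these two curves in a polarized toric surface whose polygon has no interior lattice point, in a way that Nadel vanishing would forbid in characteristic zero.
Failures of such vanishing theorems on rational surfaces were found by Cascini and Tanaka \cite{CT} and Bernasconi \cite{Be}; we do not use their examples.

In \S 2, we decide when a hypersurface $w_1^{a_1} + \cdots + w_r^{a_r} = G$ over a surface has rational singularities.
This is a characteristic free form of computations due to Merle and Teissier \cite{MT} and Howald \cite{How}, and of a case of Musta\c{t}\u{a}'s summation formula \cite{Mus}.
In \S 3, we construct a family of surfaces with a function $G$ which is more singular on the general member than on the special one.
The two are combined in \S 4.

\section*{Notations}
Varieties are integral and defined over $k$.
Sections of the canonical module $\omega$ of a normal variety are regarded as rational differential forms of top degree, and $\dlog z = dz/z$.
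For a prime divisor $E$ on a normal birational model, $\ord_E$ denotes the order along $E$ of a function or of a form.
On an affine scheme we identify a quasi-coherent sheaf with its module of sections.
A scheme is pseudo-rational if all its local rings are.
Regular local rings are pseudo-rational (\cite[\S 4]{LT}), and hence so are varieties with rational singularities.

\section{Canonical forms on suspensions in characteristic $p$}

We begin with two vanishing theorems which hold in every characteristic.
Let $S$ be a normal affine surface and $G$ a nonzero regular function on $S$.
Choose a resolution $\tilde{S} \to S$ such that $D = \divi_{\tilde{S}}(G)$ has simple normal crossing support.
For a rational number $c \geq 0$, put
\[
\J(c) = H^0(\tilde{S}, \omega_{\tilde{S}}(-\lfloor cD \rfloor)) \subset \omega_S.
\]
Thus $\eta \in \J(c)$ if and only if $\ord_E \eta + 1 > c \ord_E G$ for all prime divisors $E \subset \tilde{S}$.

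\begin{Prop}\label{surface vanishing}
We have $H^i(\tilde{S}, \omega_{\tilde{S}}(-\lfloor cD \rfloor)) = 0$ for $i > 0$.
\end{Prop}

\begin{proof}
By \cite[Theorem 10.4]{Ko}, a line bundle on $\tilde{S}$ has no higher direct images on $S$ if it is numerically equivalent over $S$ to $K_{\tilde{S}} + N + \Delta$, where $N$ is a relatively nef $\Q$-divisor and $\Delta$ is exceptional with coefficients in $[0,1)$.
Since $D$ is principal, we may take for $\Delta$ and $N$ the exceptional and the non-exceptional part of $cD - \lfloor cD \rfloor$.
\end{proof}

\begin{Prop}\label{toric vanishing}
Let $\mathfrak{b} \subset k[z_1, \dots, z_n]$ be a nonzero monomial ideal.
Let $T \to \A^n$ be a proper birational toric morphism with $T$ smooth and $\mathfrak{b}\O_T = \O_T(-Z)$.
Then $H^i(T, \omega_T(-Z)) = 0$ for $i > 0$, and $H^0(T, \omega_T(-Z))$ is spanned by the forms $z^m \dlog z_1 \wedge \cdots \wedge \dlog z_n$ with $m$ in the interior of the Newton polyhedron of $\mathfrak{b}$.
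\end{Prop}

\begin{proof}
This is well known (cf.\ \cite{How}); we recall why the characteristic plays no role.
The fan of $T$ triangulates the standard simplex in the positive orthant.
For $m \in \Z^n$, the function
\[
\psi(v) = \langle m, v \rangle - \min_{z^l \in \mathfrak{b}} \langle l, v \rangle
\]
is convex, and linear on each cone.
The \v{C}ech complex of the toric charts identifies the weight $m$ part of $H^i(T, \omega_T(-Z))$ with the reduced cohomology $\tilde{H}^{i-1}(\Sigma, k)$, where $\Sigma$ is the full subcomplex on the vertices with $\psi \leq 0$ (\cite[Theorem 9.1.3]{CLS}).
Shrinking the barycentric coordinates of the other vertices retracts the convex set $\{\psi \leq 0\}$ onto $\Sigma$.
So $\Sigma$ is contractible or empty, and it is empty exactly when $m$ is an interior point.
\end{proof}

Let $r \geq 2$ and let $a_1, \dots, a_r$ be positive integers prime to $p$ such that
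\[
\beta := 1 - \frac{1}{a_1} - \cdots - \frac{1}{a_r} > 0.
\]

\begin{Def}
The \textit{suspension} $V(S, G)$ is the hypersurface in $S \times \A^r$ defined by
\[
f = w_1^{a_1} + \cdots + w_r^{a_r} - G.
\]
\end{Def}

\begin{Thm}\label{suspension}
The suspension $V = V(S, G)$ is a normal Cohen-Macaulay variety of dimension $r+1$.
\begin{description}
\item{(i)} If $\J(\beta) = \omega_S$, then $V$ has rational singularities.
\item{(ii)} If $S$ is smooth and $\J(\beta) \neq \omega_S$, then $V$ has a resolution $\pi \colon \tilde{V} \to V$ with $\pi_{\ast}\omega_{\tilde{V}} \neq \omega_V$.
\end{description}
\end{Thm}

\begin{proof}
The scheme $V$ is Cohen-Macaulay and flat over $S$.
The polynomial $w_2^{a_2} + \cdots + w_r^{a_r} - G$ over $k(S)$ is non-constant and squarefree, so $f$ is irreducible over $k(S)$ by Eisenstein's criterion.
Hence $V$ is integral.
Its singular locus is contained in the union of $\{w = 0,\ G = 0\}$ and the fibers over the singular points of $S$.
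These sets have codimension at least two in $V$, so $V$ is normal.

We now construct a resolution.
On $\tilde{S} \times \A^r$, take as boundary the simple normal crossing divisor formed by the components of $D \times \A^r$ and the divisors $\{w_i = 0\}$.
The ideal
\[
\mathfrak{a} = (G, w_1^{a_1}, \dots, w_r^{a_r})
\]
is monomial with respect to this boundary.
Such an ideal is made invertible by repeatedly blowing up the intersection of two boundary divisors and adding the exceptional divisor to the boundary (\cite{Go}).
Let $Y \to \tilde{S} \times \A^r$ be such a modification, and write $\mathfrak{a}\O_Y = \O_Y(-Z)$ and $\divi_Y(f) = Z + \tilde{V}$.

The torus $\G_m^r$ acts on $Y$ and preserves the boundary.
So $\xi_i = w_i \partial/\partial w_i$ is a regular vector field on $Y$, tangent to the boundary.
Let $\mu$ be a generator of $\mathfrak{a}\O_Y$ near a point $P \in \tilde{V}$.
The functions $G/\mu$ and $w_i^{a_i}/\mu$ do not all vanish at $P$, while $f/\mu$ does.
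Hence $w_i^{a_i}/\mu$ is a unit at $P$ for some $i$, and
\[
\xi_i(f/\mu)(P) = a_i \, (w_i^{a_i}/\mu)(P) \neq 0.
\]
Therefore $\tilde{V}$ is smooth and has no component in the boundary.
Outside the boundary it is the hypersurface $f = 0$ in $(\tilde{S} \setminus D) \times \G_m^r$, which is irreducible and birational to $V$.
Thus $\pi \colon \tilde{V} \to V$ is a resolution.

Next we compute the cohomology of $\omega_Y(-Z)$.
Cover $\tilde{S}$ by affine open sets $U$ with \'etale coordinates $z_1, z_2$ adapted to $D$, so that $G$ is a unit times $z_1^{N_1}z_2^{N_2}$.
Over $U \times \A^r$, the modification $Y$ is the \'etale base change of a toric modification of $\A^{2+r}$, and $\mathfrak{a}$ comes from the monomial ideal $(z_1^{N_1}z_2^{N_2}, w_1^{a_1}, \dots, w_r^{a_r})$.
A lattice point $(l_1, l_2, m)$ is in the interior of the Newton polyhedron of this ideal if and only if $m \in \Z_{>0}^r$ and $l_j > c_m N_j$ for $j = 1, 2$, where
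\[
c_m = \max\Bigl\{0,\ 1 - \sum_i \frac{m_i}{a_i}\Bigr\}.
\]
By Proposition \ref{toric vanishing} and flat base change, the derived direct image of $\omega_Y(-Z)$ on $\tilde{S}$ is the sheaf
\[
\bigoplus_{m \in \Z_{>0}^r} \omega_{\tilde{S}}(-\lfloor c_m D \rfloor) \cdot \theta_m, \qquad \theta_m = w^m \dlog w_1 \wedge \cdots \wedge \dlog w_r.
\]
Proposition \ref{surface vanishing} now gives
\[
H^i(Y, \omega_Y(-Z)) = 0 \ \ (i > 0), \qquad J := H^0(Y, \omega_Y(-Z)) = \bigoplus_m \J(c_m)\,\theta_m.
\]
The same argument with the unit ideal gives $H^i(Y, \omega_Y) = 0$ for $i > 0$ and $H^0(Y, \omega_Y) = \bigoplus_m \J(0)\,\theta_m$.
In both (i) and (ii) we have $\J(0) = \omega_S$, so $H^0(Y, \omega_Y)$ is the whole of $\Omega := \omega_{S \times \A^r}$.

Since $\omega_Y(\tilde{V}) = f^{-1}\omega_Y(-Z)$, the residue sequence
\[
0 \to \omega_Y \to \omega_Y(\tilde{V}) \to \omega_{\tilde{V}} \to 0
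\]
shows that $R^i\pi_{\ast}\omega_{\tilde{V}} = 0$ for $i > 0$ and that $\pi_{\ast}\omega_{\tilde{V}} = f^{-1}J/\Omega$ inside $\omega_V = f^{-1}\Omega/\Omega$.
Consequently
\[
\omega_V/\pi_{\ast}\omega_{\tilde{V}} \simeq \bigoplus_{m \in \Z_{>0}^r} \omega_S/\J(c_m).
\]
The largest $c_m$ is $\beta$, attained at $m = (1, \dots, 1)$.
This proves (ii).
In the case (i) we obtain $R\pi_{\ast}\omega_{\tilde{V}} = \omega_V$.
As $V$ is Cohen-Macaulay, Grothendieck duality gives $R\pi_{\ast}\O_{\tilde{V}} = R\mathcal{H}om(\omega_V, \omega_V) = \O_V$.
\end{proof}

\section{Tangent subtori and a family of rational surfaces}

Consider the following four linear forms in the exponents of a Laurent monomial $x^ay^bh^e$:
\[
v_1 = a, \quad v_2 = 2e - a, \quad v_3 = a + pb - e, \quad v_4 = (p+1)e - a - pb.
\]
Let $A \subset k[x^{\pm 1}, y^{\pm 1}, h]$ be spanned by the monomials on which all $v_i$ are non-negative, and grade $A$ by $e$.
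Then $\Spec A$ is the affine toric threefold attached to the cone over a rational parallelogram.
We call its torus fixed point the \textit{vertex}.
The ring $A$ is normal and Cohen-Macaulay, and $\omega_A$ is spanned by the forms
\[
x^ay^bh^e \dlog x \wedge \dlog y \wedge \dlog h
\]
with all $v_i > 0$ (\cite[Theorem 6.3.5]{BH}).

Define homogeneous elements of degrees $p$ and $1$ by
\begin{align*}
G &= h^p\, y^{-1}(y-1)^p(y - x^p)^2, \\
t &= h\, \lambda(x, y), \qquad \lambda(x,y) = \lambda_1 y + \lambda_2 x + \lambda_3 x^2 + \lambda_4 xy.
\end{align*}
Here $\lambda_1, \dots, \lambda_4 \in k^{\times}$ are chosen so that $\lambda_1\lambda_3 \neq \lambda_2\lambda_4$, $\lambda(1,1) \neq 0$, and the polynomials
\[
\lambda(x, 1) \quad \text{and} \quad \lambda(x, x^p)/x = \lambda_2 + \lambda_3 x + \lambda_1 x^{p-1} + \lambda_4 x^p
\]
have no multiple roots.
Each of these is a non-empty open condition on $(\lambda_i) \in k^4$; for the last one, take $\lambda_1 = 0$.

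\begin{Prop}\label{toric}
\
\begin{description}
\item{(i)} The elements $G$ and $t$ belong to $A$, and $\omega_A$ is zero in degrees $\leq 1$.
\item{(ii)} The surface $S_1 = \Spec A/(t-1)$ is smooth and irreducible.
\item{(iii)} The surface $S_0 = \Spec A/(t)$ is normal and irreducible, smooth outside the vertex, and has function field $k(x, h)$.
\item{(iv)} We have $\ord_{\Gamma} G \leq p$ for every curve $\Gamma \subset S_0$.
\end{description}
\end{Prop}

\begin{proof}
(i) The Newton polygon of $G$ is the parallelogram with vertices
\begin{equation}\label{corners}
yh^p, \quad y^{p+1}h^p, \quad x^{2p}y^{-1}h^p, \quad x^{2p}y^{p-1}h^p.
\end{equation}
These lie on the four extremal rays $v_i = v_j = 0$, where $i \in \{1,2\}$ and $j \in \{3,4\}$.
Hence $G \in A$.
The following table shows that $t \in A$.
\[
\begin{array}{c|cccc}
 & v_1 & v_2 & v_3 & v_4 \\ \hline
yh & 0 & 2 & p-1 & 1 \\
xh & 1 & 1 & 0 & p \\
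x^2h & 2 & 0 & 1 & p-1 \\
xyh & 1 & 1 & p & 0
\end{array}
\]
If all $v_i$ are positive on $x^ay^bh^e$, then $e \geq 1$.
For $e = 1$ we would have $a = 1$ and $0 < pb < p$, which is impossible.

(ii) For $i \in \{1,2\}$ and $j \in \{3,4\}$, the cross product of the coefficient vectors of $v_i$ and $v_j$ is, up to sign, one of the exponent vectors in \eqref{corners}.
These vectors are primitive.
So $v_i, v_j$ are part of a lattice basis, and the corresponding toric chart is $\A^2 \times \G_m$.
The four charts cover the complement of the vertex, which is therefore smooth.
Since $t$ has degree one, $\Spec A[1/t] \simeq S_1 \times \G_m$, and (ii) follows.

(iii) We go through the torus orbits.
In the open orbit, $S_0$ is the product of $\G_m$ and the curve $\lambda = 0$.
Because $\lambda_1\lambda_3 \neq \lambda_2\lambda_4$, this curve is the graph
\[
y = -x(\lambda_2 + \lambda_3x)/(\lambda_1 + \lambda_4x),
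\]
which is smooth.
Each column of the table contains exactly one zero, so $S_0$ does not meet the two dimensional orbits.
A one dimensional orbit is given by $c_i = c_j = 0$ in a chart $\A^2 \times \G_m$, where a monomial is a unit times $c_i^{v_i}c_j^{v_j}$.
Exactly one row of the table has $(v_i, v_j) = (1, 0)$.
Hence $\partial t/\partial c_i$ does not vanish on this orbit.
So $S_0$ is smooth outside the vertex.
It is Cohen-Macaulay and, being a cone, connected.
Thus it is normal and irreducible.

(iv) On a one dimensional orbit, $G$ restricts to one of the monomials \eqref{corners} up to sign, so it has no zero there.
In the open orbit, our conditions on $\lambda$ say that the curve $\lambda = 0$ meets the curves $y = 1$ and $y = x^p$ transversally and avoids their only common point $(1,1)$.
Hence $\ord_{\Gamma}G \in \{0, 2, p\}$.
\end{proof}

We compare the singularities of $G$ on the two surfaces.
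The next proof follows the pattern of the Flenner-Watanabe criterion for graded rational singularities (\cite{Fl}, \cite{Wa}).

\begin{Prop}\label{special}
For $(S_0, G)$ and a suitable resolution, we have $\J(c) = \omega_{S_0}$ whenever $0 \leq c < 1/p$.
\end{Prop}

\begin{proof}
Start from the minimal resolution of $S_0$, and keep blowing up the points where the support of the divisor of $G$ is not a simple normal crossing divisor.
The group $k^{\times}$ acts on the resulting surface $\tilde{S}_0$.
Being divisible, it preserves each component of $D$.
These components include all exceptional curves.

By Proposition \ref{toric}(i), the graded module $\omega_{S_0} = t^{-1}\omega_A/\omega_A$ is zero in degrees $\leq 0$.
Let $\eta \in \omega_{S_0}$ be nonzero and homogeneous, of degree $j \geq 1$, and let $E$ be a component of $D$.
We have to prove that
\begin{equation}\label{inequality}
\ord_E \eta + 1 - c \ord_E G > 0.
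\end{equation}

Since $\ord_E$ is $k^{\times}$-invariant, its value on a sum of homogeneous elements of distinct degrees is the minimum of their values.
Its restriction to $k(x)$ is a non-negative multiple of the order at a point of $\mathbb{P}^1$.
Let $z$ be a generator of the field $k(x)$ which vanishes at this point.
For $(\mu, \nu) \in \Q_{\geq 0} \times \Q$, denote by $v_{\mu, \nu}$ the monomial valuation of $k(z, h)$ with weights $\mu$ and $\nu$.
Then $\ord_E$ is one of the $v_{\mu, \nu}$.

Write $\eta = \varphi \dlog z \wedge \dlog h$ with $\varphi \in k(z)h^j$, and put
\[
\ell(\mu, \nu) = v_{\mu, \nu}(\varphi) - c\, v_{\mu, \nu}(G).
\]
This function is linear, because $\varphi$ and $G$ are homogeneous.
If $v_{\mu, \nu} = \ord_F$ for a prime divisor $F$, a unimodular monomial change of coordinates shows that $\dlog z \wedge \dlog h$ has a simple pole along $F$.
In that case
\[
\ell(\mu, \nu) = \ord_F \eta + 1 - c \ord_F G.
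\]
In particular, by Proposition \ref{toric}(iv), $\ell(\mu, \nu) > 0$ when $v_{\mu, \nu}$ is a positive multiple of $\ord_{\Gamma}$ for a curve $\Gamma \subset S_0$.
We also have $\ell(0, 1) = j - cp > 0$.

Now let $\ord_E = v_{\mu, \nu}$.
Let $\epsilon \geq 0$ be the minimum of $\ord_E(g)/\deg g$ as $g$ runs over finitely many homogeneous generators of the $k$-algebra $A/(t)$.
The valuation $v_{\mu, \nu - \epsilon}$ is non-negative on $A/(t)$ and vanishes on one of the generators.
Its center is therefore a homogeneous prime ideal other than the vertex.
So it is either trivial or a positive multiple of some $\ord_{\Gamma}$.
In the first case $\epsilon > 0$.
In both cases
\[
\ell(\mu, \nu) = \ell(\mu, \nu - \epsilon) + \epsilon\, \ell(0, 1) > 0,
\]
which is \eqref{inequality}.
\end{proof}

\begin{Prop}\label{general}
For $(S_1, G)$ and a suitable resolution, we have $\J(c) \neq \omega_{S_1}$ whenever
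\[
c \geq \frac{p+1}{p(p+2)}.
\]
\end{Prop}

\begin{proof}
At the point $(x, y, h) = (1, 1, 1/\lambda(1,1))$ of $S_1$, the functions $u = x - 1$ and $v = y - 1$ are local coordinates.
Since the characteristic is $p$, we have $y - x^p = v - u^p$.
Hence $G$ is a unit times $v^p(v - u^p)^2$.
Choose a resolution containing the divisor $E$ of the monomial valuation with $\ord_E u = 1$ and $\ord_E v = p$.
If $\eta \in \omega_{S_1}$ is a generator at our point, then
\[
\ord_E \eta + 1 = p + 1, \qquad \ord_E G = p(p+2).
\]
So $\eta \notin \J(c)$.
\end{proof}

\section{Rational singularities with non-rational deformations}

Propositions \ref{special} and \ref{general} apply simultaneously to the exponents in a non-empty interval.
We choose the suspension so that $\beta$ falls into it.

\begin{Prop}\label{exponents}
Put $r = d - 1$.
There exist positive integers $a_1, \dots, a_r$ prime to $p$ such that
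\begin{equation}\label{interval}
\frac{p+1}{p(p+2)} < \beta = 1 - \sum_{i=1}^r \frac{1}{a_i} < \frac{1}{p}.
\end{equation}
\end{Prop}

\begin{proof}
For $p = 2$, take $(a_1, a_2) = (3, 5)$, so that $3/8 < \beta = 7/15 < 1/2$.
For $p = 3$, take $(a_1, a_2) = (2, 5)$, so that $4/15 < \beta = 3/10 < 1/3$.

For $p \geq 5$, put $\rho_0 = 1 - \frac{p+1}{p(p+2)}$.
Inductively, let $a_i$ be the least integer prime to $p$ with $a_i > 1/\rho_{i-1}$, and put $\rho_i = \rho_{i-1} - 1/a_i > 0$.
The inequalities \eqref{interval} amount to $0 < \rho_r < \frac{1}{p(p+2)}$.
Write $n_i = 1/\rho_i$.
From $a_i \leq n_{i-1} + 2$, we get $n_i \geq n_{i-1} + n_{i-1}^2/2$.
As $n_0 > 1$, this gives $n_3 > 6$, and then $n_r > 2 \cdot 3^{2^{r-3}}$.
Since $2^{r-4} \geq \log_2 p$, we conclude that $n_r > 2p^2 \geq p(p+2)$.
\end{proof}

Fix such integers and put $N = a_1 \cdots a_r$.
Let $\Lambda$ be either $k[s]$ or a complete discrete valuation ring of characteristic zero with uniformizer $s$ and residue field $k$.
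In the latter case, lift the $\lambda_i$ to $\Lambda$.
Let $A_{\Lambda}$ be the $\Lambda$-algebra spanned by the same monomials as $A$, and define $G, t \in A_{\Lambda}$ by the formulas of \S 3.

\begin{Def}
We put
\[
X_{\Lambda} = \Spec A_{\Lambda}[w_1, \dots, w_r]/(t - s^N,\ w_1^{a_1} + \cdots + w_r^{a_r} - G).
\]
Let $o \in X_{\Lambda}$ be the point where $s$, the $w_i$ and all monomials of positive degree vanish.
For $\Lambda = k[s]$, we write $X = X_{\Lambda}$ and denote by $X_c$ the fiber over $s = c$.
\end{Def}

For either choice of $\Lambda$, the fiber over $s = 0$ is $X_0 = V(S_0, G)$.
The two equations form a regular sequence modulo $s$, so $X_{\Lambda}$ is flat over $\Lambda$ along this fiber.
Since $X_0$ is normal and Cohen-Macaulay, so is $X_{\Lambda}$ along $X_0$.
For $\Lambda = k[s]$, the rescaling $h \mapsto s^Nh$, $w_i \mapsto s^{pN/a_i}w_i$ gives an isomorphism
\begin{equation}\label{trivial}
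X \setminus X_0 \simeq V(S_1, G) \times \G_m
\end{equation}
over $\G_m$.
Hence $X$ is a normal Cohen-Macaulay variety, flat over $\A^1$ of relative dimension $r + 1 = d$.

We treat the fibers first and the total space afterwards.

\begin{Thm}\label{fibers}
The variety $X_0$ has rational singularities.
For $c \neq 0$, the variety $X_c$ is normal and not pseudo-rational.
The generic fiber of $\Spec \O_{X,o} \to \A^1$ is not pseudo-rational either.
\end{Thm}

\begin{proof}
The first assertion follows from $\beta < 1/p$, Proposition \ref{special} and Theorem \ref{suspension}(i).

By \eqref{trivial}, the fiber $X_c$ is isomorphic to $V = V(S_1, G)$.
By the other inequality in \eqref{interval}, Proposition \ref{general} and Theorem \ref{suspension}(ii), there are a resolution $\pi \colon \tilde{V} \to V$ and a closed point $P \in V$ at which $\pi_{\ast}\omega_{\tilde{V}} \neq \omega_V$.
This gives the second assertion.

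The resolution $\pi \times \mathrm{id}_{\G_m}$ shows that $X$ is not pseudo-rational at the generic point of the curve $\{P\} \times \G_m$.
This curve dominates $\A^1$.
Its closure contains $o$, because all exponents in the rescaling are positive.
The last assertion follows.
\end{proof}

\begin{Thm}\label{total}
There is an integer $e_0$, depending only on $p$ and the $a_i$, such that $\O_{X_{\Lambda}, o}$ is not pseudo-rational whenever $p \in s^{e_0}\Lambda$.
\end{Thm}

\begin{proof}
We exhibit a section of the canonical module with a pole along a divisor over $o$.

All $v_i$ are positive on $x^2yh^2$.
So the relative form
\[
\alpha = x^2yh^2 \dlog x \wedge \dlog y \wedge \dlog h \wedge dw_1 \wedge \cdots \wedge dw_r
\]
is regular on the part of $\Spec A_{\Lambda}[w]$ which does not lie over the vertex section.
This part is smooth over $\Lambda$, and its complement meets $X_{\Lambda}$ in codimension three.
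By adjunction and reflexivity, the iterated residue $\eta$ of $\alpha/((t - s^N)f)$ is a section of $\omega_{X_{\Lambda}/\Lambda}$.
Eliminating $h$ by the equation $h\lambda = s^N$, we find
\[
\eta = \pm\, s^N \frac{x}{\lambda^2} \cdot \frac{dx \wedge dy \wedge dw_2 \wedge \cdots \wedge dw_r}{a_1w_1^{a_1-1}}.
\]

By \eqref{interval}, there is a positive integer $M$ with
\[
\kappa := N(1 - p\beta) - NM\bigl(p(p+2)\beta - (p+1)\bigr) \leq -2.
\]
Put $e_0 = pNM$ and $L = pN + p(p+2)NM$.
Introduce variables $u, v, z_1, \dots, z_r$ by
\begin{equation}\label{chart}
x = 1 + s^{NM}u, \quad y = 1 + s^{pNM}v, \quad h = s^N/\lambda(x,y), \quad w_i = s^{L/a_i}z_i.
\end{equation}
Since $p \in s^{e_0}\Lambda$, the binomial theorem gives $x^p = 1 + s^{pNM}(u^p + s\theta)$ with $\theta \in \Lambda[u]$.
Hence $f = s^Lf'$, where
\[
f' = z_1^{a_1} + \cdots + z_r^{a_r} - \lambda^{-p}y^{-1}v^p(v - u^p - s\theta)^2.
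\]
Let
\[
U = \Spec \Lambda[u, v, z_1, \dots, z_r][1/(xy\lambda z_1)]/(f').
\]
As $\partial f'/\partial z_1$ is a unit, $U$ is smooth over $\Lambda$, and $\gamma = du \wedge dv \wedge dz_2 \wedge \cdots \wedge dz_r$ generates $\omega_{U/\Lambda}$.
The divisor $\{s = 0\}$ of $U$ is non-empty, because $\lambda(1,1) \neq 0$ in $k$.

The formulas \eqref{chart} define a morphism $U \to X_{\Lambda}$.
It is an open immersion where $s \neq 0$, and it contracts $\{s = 0\}$ to $o$.
On $U$, the form $\eta$ is a unit times $s^{\kappa}\gamma$, since
\[
N + (p+1)NM + L\Bigl(\sum_i \frac{1}{a_i} - 1\Bigr) = N + (p+1)NM - \beta L = \kappa.
\]

Take a connected component of $U$ which meets $\{s = 0\}$, and base change it to $R = \O_{X_{\Lambda}, o}$.
By Nagata's compactification theorem and normalization, it becomes an open subscheme of a normal scheme $Y$ with a proper birational morphism $\pi \colon Y \to \Spec R$.
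The section $\eta \in \omega_R$ has a pole of order $-\kappa \geq 2$ along a prime divisor of $Y$.
Therefore $\pi_{\ast}\omega_Y \neq \omega_R$.
\end{proof}

The hypothesis of Theorem \ref{total} is automatic for $\Lambda = k[s]$.
Thus Theorems \ref{fibers} and \ref{total} prove Theorem \ref{main}, Corollary \ref{localization} and Theorem \ref{mixed}.

\begin{Rem}
Since the pole found above has order at least two, $\O_{X,o}$ is not even pseudo-Du Bois in the sense of \cite[Definition 2.1]{KTY}, whereas $\O_{X_0, o}$ is.
So this property does not deform either, in contrast with the theorem of \cite{KS} in characteristic zero.
\end{Rem}

\begin{Rem}
The singularity of $X_0$ is not isolated.
Our examples do not decide Question \ref{question} for a two dimensional special fiber, and we do not know whether $d$ can be bounded independently of $p$.
\end{Rem}

\begin{thebibliography}{KTY}

\bibitem[Be]{Be} F. Bernasconi, Kawamata-Viehweg vanishing fails for log del Pezzo surfaces in characteristic 3, J. Pure Appl. Algebra 225 (2021), 106727.

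\bibitem[BH]{BH} W. Bruns and J. Herzog, Cohen-Macaulay rings, revised edition, Cambridge University Press, 1998.

\bibitem[CT]{CT} P. Cascini and H. Tanaka, Smooth rational surfaces violating Kawamata-Viehweg vanishing, Eur. J. Math. 4 (2018), 162--176.

\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling, Higher direct images of the structure sheaf in positive characteristic, Algebra Number Theory 5 (2011), 693--775.

\bibitem[CLS]{CLS} D. Cox, J. Little and H. Schenck, Toric varieties, American Mathematical Society, 2011.

\bibitem[El]{El} R. Elkik, Singularit\'es rationnelles et d\'eformations, Invent. Math. 47 (1978), 139--147.

\bibitem[FW]{FW} R. Fedder and K.-i. Watanabe, A characterization of $F$-regularity in terms of $F$-purity, in Commutative algebra (Berkeley, 1987), Springer, 1989, 227--245.

\bibitem[Fl]{Fl} H. Flenner, Rationale quasihomogene Singularit\"aten, Arch. Math. 36 (1981), 35--44.

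\bibitem[Go]{Go} R. A. Goward, A simple algorithm for principalization of monomial ideals, Trans. Amer. Math. Soc. 357 (2005), 4805--4812.

\bibitem[HH]{HH} M. Hochster and C. Huneke, $F$-regularity, test elements, and smooth base change, Trans. Amer. Math. Soc. 346 (1994), 1--62.

\bibitem[Ho]{How} J. Howald, Multiplier ideals of monomial ideals, Trans. Amer. Math. Soc. 353 (2001), 2665--2671.

\bibitem[KTY]{KTY} T. Kawakami, S. Takagi and S. Yoshikawa, Quasi-$F$-singularities and singularities in birational geometry, arXiv:2606.31666.

\bibitem[Ko]{Ko} J. Koll\'ar, Singularities of the minimal model program, Cambridge University Press, 2013.

\bibitem[KS]{KS} S. Kov\'acs and K. Schwede, Du Bois singularities deform, Adv. Stud. Pure Math. 70 (2016), 49--65.

\bibitem[LT]{LT} J. Lipman and B. Teissier, Pseudo-rational local rings and a theorem of Brian\c{c}on-Skoda about integral closures of ideals, Michigan Math. J. 28 (1981), 97--116.

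\bibitem[MS]{MS} L. Ma and K. Schwede, Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras, Duke Math. J. 170 (2021), 2815--2890.

\bibitem[MT]{MT} M. Merle and B. Teissier, Conditions d'adjonction, d'apr\`es Du Val, in S\'eminaire sur les singularit\'es des surfaces, Lecture Notes in Math. 777, Springer, 1980, 229--245.

\bibitem[Mu1]{Mu1} T. Murayama, A uniform treatment of Grothendieck's localization problem, Compos. Math. 158 (2022), 57--88.

\bibitem[Mu2]{Mu2} T. Murayama, Relative vanishing theorems for $\mathbf{Q}$-schemes, arXiv:2101.10397.

\bibitem[Mus]{Mus} M. Musta\c{t}\u{a}, The multiplier ideals of a sum of ideals, Trans. Amer. Math. Soc. 354 (2002), 205--217.

\bibitem[Sm]{Sm} K. E. Smith, $F$-rational rings have rational singularities, Amer. J. Math. 119 (1997), 159--180.

\bibitem[Wa]{Wa} K.-i. Watanabe, Rational singularities with $k^{\ast}$-action, in Commutative algebra (Trento, 1981), Dekker, 1983, 339--351.

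\end{thebibliography}

\end{document}
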